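\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,geometry}
\newtheorem{problem}{Problem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\MH}{\mathcal H}
\newcommand{\MR}{\mathcal R}
\newcommand{\MS}{\mathcal S}
\newcommand{\ML}{\mathcal L}
\newcommand{\ddbar}{\partial\bar\partial}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\title{Convexity Characterizes Non-Degenerate Geodesics\\ in the Space of K\"ahler Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On an arbitrary compact K\"ahler manifold we define convex paths of K\"ahler potentials, by letting the tensor $S$ in Hu's $(S,\omega_0)$-convexity depend holomorphically on the complex time and on the first derivatives of the potential. We prove that two potentials are joined by a $C^2$ geodesic with non-degenerate metrics if and only if they are joined by a convex path. As a consequence, the existence of such a geodesic is an open condition on the endpoints in the $C^2$ topology.
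\end{abstract}

\section{Introduction}
This paper is concerned with two questions. First, which pairs of K\"ahler potentials are joined by a geodesic in the classical sense, that is, by a twice differentiable solution of the geodesic equation whose metrics stay positive? Second, if a pair is joined by such a geodesic, is the same true of all nearby pairs?

Hu \cite{HuConvex} showed that on flat manifolds a convexity condition on the endpoints keeps the metrics from degenerating, and he suggested that convexity is also necessary. We formulate convexity on every compact K\"ahler manifold and prove that, in this form, it is both necessary and sufficient. This gives a criterion for the first question and a positive answer to the second.

Section \ref{sec:background} recalls the problem and earlier work, section \ref{sec:results} contains the definitions and the theorems, section \ref{sec:structure} outlines the proofs, and section \ref{sec:facts} lists the results that we quote.

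\subsection{Background}\label{sec:background}
Let $(V,\omega_0)$ be a compact connected K\"ahler manifold of dimension $n$, with $\omega_0=i\,b_{\alpha\bar\beta}dz^\alpha\wedge d\bar z^\beta$. Put $\omega_\varphi=\omega_0+i\ddbar\varphi$ and
\[
\MH=\{\varphi\in C^\infty(V)\mid \omega_\varphi>0\}.
\]
We write $\tau=t+iy$ and $\MS=\{0\le t\le1\}\subset\C$, and denote by $\Omega_0$ the pull-back of $\omega_0$ to $\C\times V$. By \cite{Mabuchi,Semmes,DonSym}, geodesics of the $L^2$ metric on $\MH$ are described by the following problem.

\begin{problem}[Geodesic Problem]\label{prob:geo}
Given $\varphi_0,\varphi_1\in\MH$, find $\Phi(\tau,z)=\varphi_t(z)$ on $\MS\times V$, with the given values at $t=0,1$, such that
\begin{equation}\label{eq:HCMA}
\Omega_0+i\ddbar\Phi\ge0,\qquad(\Omega_0+i\ddbar\Phi)^{n+1}=0.
\end{equation}
\end{problem}

As in \cite{HuObstacle}, a \emph{non-degenerate geodesic} is a solution of class $C^2(\MS\times V)$ with $\omega_{\varphi_t}>0$ for all $t$. For such a solution $\Omega_0+i\ddbar\Phi$ has the maximum rank $n$. We also need the problem over a disc.

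\begin{problem}[Dirichlet Problem over a Disc]\label{prob:disc}
Given a smoothly bounded, bounded, simply connected domain $\MR\subset\C$ and a smooth map $F:\partial\MR\to\MH$, find a solution of \eqref{eq:HCMA} on $\MR\times V$ with boundary value $F$.
\end{problem}

A solution of Problem \ref{prob:disc} is \emph{regular} if it is smooth on $\overline\MR\times V$ and $\Phi(\tau,\cdot)\in\MH$ for all $\tau\in\overline\MR$.

Problem \ref{prob:geo} always has a unique weak solution, and it is $C^{1,1}$ \cite{Chen,CTW}. It need not be $C^2$ \cite{LV,DL,DarvasMorse}. Whether its metrics must stay positive was a folklore question \cite[Question 2.3]{DarvasSurvey}. Xiao and Yao \cite{XY} and Guo and Sheng \cite{GS} have recently shown that they need not. So some condition on the endpoints is required.

The known sufficient conditions rely on symmetry, smallness or flatness. Torus invariant potentials on a toric manifold are joined by smooth geodesics \cite{Guan}. Chen, Feldman and Hu \cite{CFH} obtained non-degenerate geodesics between potentials which are small in $C^5$, and Hu \cite{HuLower} proved a lower bound for the metrics when the endpoints are small in $C^2$. On flat manifolds, convex endpoints give a lower bound for the metrics. This is due to Guan and Phong \cite{GP} for $n=1$ and to Hu \cite{HuConvex} for all $n$; see \cite{HuRing} for an analogue on rings in $\C^n$.

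Donaldson \cite{DonDiscs} proved that regular solvability of Problem \ref{prob:disc} is an open condition. His proof perturbs a compact family of holomorphic discs. It does not apply to Problem \ref{prob:geo}, where the discs become infinite strips. In fact, the existence of a \emph{smooth} geodesic is not an open condition, even near a constant geodesic \cite{HuObstacle}.

\subsection{Notation, Constructions and Main Results}\label{sec:results}
We use the space of first derivatives introduced in \cite{Semmes,DonDiscs}. Over a chart of $V$ on which $\omega_0=i\ddbar\rho$, take coordinates $(z,p)$ with $p\in\C^n$, and glue these pieces so that
\[
P=p_\alpha dz^\alpha-\partial\rho
\]
is a well defined covector on $V$. The result is a complex manifold $\pi:W\to V$ with the holomorphic symplectic form $\Theta=dp_\alpha\wedge dz^\alpha$. A function $\varphi\in C^2(V)$ has a graph
\[
\Lambda_\varphi=\{P=\partial\varphi\}\subset W.
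\]
Write vectors in $TW$ as $v=(\xi,\eta)$, with $\xi=dz(v)$ and $\eta=dp(v)$. Then $T\Lambda_\varphi$ is given by
\begin{equation}\label{eq:tangent}
\eta=B\xi+A\bar\xi,\qquad A_{\alpha\bar\beta}=(\rho+\varphi)_{\alpha\bar\beta},\qquad B_{\alpha\beta}=(\rho+\varphi)_{\alpha\beta}.
\end{equation}
It follows that $\Theta=i\,\pi^*\omega_\varphi$ on $\Lambda_\varphi$. So if $\omega_\varphi>0$, then $\Theta$ is purely imaginary and non-degenerate on $\Lambda_\varphi$, and $\Lambda_\varphi$ is totally real.

For $L>0$ let $C_L=\C/iL\Z$. We use the same letter for $\tau\in\C$ and its image in $C_L$.

\begin{definition}[Splitting]
A splitting on an open set $U\subset C_L\times W$ assigns to each $(\tau,w)\in U$, holomorphically, a complex Lagrangian subspace of $T_wW$ transverse to the fiber of $\pi$. In coordinates the subspace is $\{\eta=S\xi\}$, where $S(\tau,z,p)$ is a holomorphic symmetric matrix.
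\end{definition}

If $v=x+g$, with $x$ tangent to the fiber and $g$ in this subspace, we put
\begin{equation}\label{eq:q}
q_S(v)=\Theta(x,g)=\xi\cdot(\eta-S\xi).
\end{equation}
This is a holomorphic quadratic form, independent of coordinates. On $T\Lambda_\varphi$,
\begin{equation}\label{eq:req}
\re q_S(v)=A_{\alpha\bar\beta}\xi^\alpha\bar\xi^\beta+\re\big((B-S)_{\alpha\beta}\xi^\alpha\xi^\beta\big).
\end{equation}

\begin{definition}[Strict $S$-Convexity]
Let $S$ be a splitting on $U$. A path $\psi_t\in C^2(V)$, $t\in I$, is strictly $S$-convex if, whenever $t=\re\tau\in I$, the set $\{\tau\}\times\Lambda_{\psi_t}$ lies in $U$ and $\re q_S$ is positive definite on the tangent spaces of $\Lambda_{\psi_t}$.
\end{definition}

\begin{definition}[Convex Path]
A smooth path in $\MH$, defined on a compact interval, is convex if it is strictly $S$-convex for some splitting $S$ on some Stein open set $U\subset C_L\times W$.
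\end{definition}

When $\omega_0$ is flat, $W$ is Stein and every parallel symmetric tensor $S$ is a splitting. Positivity of \eqref{eq:req} is then the strict $(S,\omega_0)$-convexity of \cite{HuConvex}. Note that a convex path is not required to satisfy any differential equation.

\begin{theorem}[Criterion for Non-Degenerate Geodesics]\label{thm:main}
Two potentials $\varphi_0,\varphi_1\in\MH$ are joined by a non-degenerate geodesic if and only if they are joined by a convex path. Moreover, if a smooth path $\psi_t$, $t\in[0,1]$, joining them is strictly $S$-convex for a splitting $S$ on a Stein open set, then so is the geodesic.
\end{theorem}

\begin{theorem}[Openness]\label{thm:open}
The set of pairs in $\MH\times\MH$ that are joined by a non-degenerate geodesic is path connected, and it is open in the $C^2$ topology. Each of its points has a $C^2$ neighborhood on which the geodesics satisfy $\omega_{\varphi_t}\ge c\,\omega_0$, with one constant $c>0$.
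\end{theorem}

For example, Theorem \ref{thm:open} applies to arbitrary small perturbations of the endpoints of a toric geodesic, or of a geodesic generated by a holomorphic vector field, of any length.

The criterion also gives conditions that can be read off from the potentials. Let $\nabla$ be the connection of $\omega_0$, and let $R$ be its curvature, so that $R_{\alpha\bar\gamma\beta\bar\delta}=-\partial_\beta\partial_{\bar\delta}b_{\alpha\bar\gamma}$ at the center of normal coordinates. Indices are raised with $b$.

\begin{theorem}[Explicit Conditions]\label{thm:explicit}
\begin{itemize}
\item[(a)] For every $\delta>0$ there is $\varepsilon>0$ such that any two elements of $\MH$ satisfying
\[
|\partial\varphi|<\varepsilon,\qquad (b_{\alpha\bar\beta}+\varphi_{\alpha\bar\beta})\xi^\alpha\bar\xi^\beta+\re(\nabla_\alpha\nabla_\beta\varphi\,\xi^\alpha\xi^\beta)\ge\delta|\xi|^2
\]
are joined by a non-degenerate geodesic.
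\item[(b)] Suppose that $\nabla R=0$ and $R(\xi,\bar\xi,\zeta,\bar\zeta)\ge-\kappa|\xi|^2|\zeta|^2$, with $\kappa\ge0$. Consider the set of $\varphi\in\MH$ such that $\kappa|\partial\varphi|^2<1$ and, for $\xi\ne0$,
\[
(b_{\alpha\bar\beta}+\varphi_{\alpha\bar\beta})\xi^\alpha\bar\xi^\beta+\re\Big[\big(\nabla_\alpha\nabla_\beta\varphi+\tfrac12R_\alpha{}^\gamma{}_\beta{}^\delta\varphi_\gamma\varphi_\delta\big)\xi^\alpha\xi^\beta\Big]>0 .
\]
Any two potentials in the same path component of this set are joined by a non-degenerate geodesic, and both inequalities hold along it.
\end{itemize}
\end{theorem}

Part (a) assumes no upper bound on second derivatives. Part (b) covers all compact locally symmetric K\"ahler manifolds. On flat manifolds and on Hermitian symmetric spaces of compact type we can take $\kappa=0$, and there is no restriction on the gradient.

\begin{remark}
The $C^2$ regularity is part of the conclusion in one direction of Theorem \ref{thm:main} and part of the hypothesis in the other. We do not prove here that a $C^{1,1}$ geodesic with a positive lower bound for its metrics yields a convex path.
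\end{remark}

\subsection{Structure of the Paper}\label{sec:structure}
In section \ref{sec:apriori} we observe that $\re q_S$ is harmonic on the variation fields of the Monge--Amp\`ere foliation. This takes the place of the computation with fourth derivatives in \cite{HuConvex}, and it also gives compactness of the leaves.

In section \ref{sec:existence} we solve Problem \ref{prob:disc} for convex data by the method of continuity. The model is the use of convexity for holomorphic discs by Lempert \cite{Lempert} and Slodkowski \cite{Slodkowski}. We then exhaust the strip by long discs, a device also used in \cite{CFH}, and obtain the geodesic.

In section \ref{sec:necessity} we prove the converse. The splitting is obtained by reflecting the fibers of $\pi$, along each leaf, in the middle line of the strip. It is then approximated by a holomorphic one on a Stein neighborhood of the geodesic. Theorems \ref{thm:open} and \ref{thm:explicit} are deduced in section \ref{sec:applications}.

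\subsection{Results That We Quote}\label{sec:facts}
Besides the comparison principle for \eqref{eq:HCMA}, we use the following.
\begin{itemize}
\item[(F1)] \cite{Semmes}, \cite[Theorem 1 and its proof]{DonDiscs}. For a regular solution of Problem \ref{prob:disc}, the kernel of $\Omega_0+i\ddbar\Phi$ integrates to a smooth foliation by graphs of holomorphic maps $f:\overline\MR\to V$. Their lifts $w(\tau)\in\Lambda_{\Phi(\tau,\cdot)}$ are holomorphic maps to $W$. Regular solutions persist, and vary continuously, under small $C^\infty$ perturbations of $F$.
\item[(F2)] Elliptic theory for totally real boundary conditions; see \cite[Appendices B, C]{MS} and \cite{Vekua}. A holomorphic map with bounded gradient, with values in a compact set and with boundary values in a smooth family of maximally totally real submanifolds, is smooth up to the boundary, with uniform local $C^k$ bounds. The linear problem satisfies Schauder estimates. A holomorphic section which is locally in the Hardy class $H^2$, with boundary values almost everywhere in a smooth maximally totally real subbundle, is smooth up to the boundary, and its $C^k$ norms are locally bounded by its $L^2$ norm.
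\item[(F3)] \cite{HW}. A compact totally real $C^1$ submanifold has a basis of Stein neighborhoods. Continuous functions on it are uniform limits of functions holomorphic near it.
\item[(F4)] \cite{Hormander,Narasimhan}. A manifold with a continuous strictly plurisubharmonic exhaustion is Stein. A Stein manifold embeds properly in some $\C^N$, and Cartan's Theorems A and B hold on it. On a relatively compact Stein open subset of it, $\bar\partial$ can be solved with $L^2$ estimates.
\end{itemize}

Splittings are the holomorphic sections of an affine bundle modeled on the pull-back of $\mathrm{Sym}^2T^*V$. On a Stein set this affine bundle has a holomorphic section, and the vector bundle is a direct summand of a trivial one. So the approximation of its sections reduces to the approximation of functions.

\section{Apriori Estimates}\label{sec:apriori}
In this section and the next, $S$ is a splitting on a Stein open set $U$, $q=q_S$, and $\psi_t$, $t\in I$, is a smooth strictly $S$-convex path on a compact interval. Fix a proper holomorphic embedding $Z:U\to\C^N$, and put $|v|=|dZ(0,v)|$ for $v\in TW$. There are a compact set $K_0\subset U$ and $c>0$ such that, for $t=\re\tau\in I$,
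\begin{equation}\label{eq:data}
\{\tau\}\times\Lambda_{\psi_t}\subset K_0,\qquad \re q(v)\ge c|v|^2\quad\text{on }T\Lambda_{\psi_t}.
\end{equation}
Let $K$ be the holomorphic hull of $K_0$ in $U$. It is compact.

Let $\MR\subset\{\re\tau\in I\}$. We call a regular solution $\Phi$ of Problem \ref{prob:disc} with $F(\tau)=\psi_{\re\tau}$ \emph{admissible} if $\{\tau\}\times\Lambda_\tau\subset U$ for all $\tau\in\overline\MR$, where $\Lambda_\tau=\Lambda_{\Phi(\tau,\cdot)}$.

The lifts $w$ in (F1) are called \emph{leaves}. Differentiating the family of leaves gives the \emph{variation fields}. These are holomorphic sections $v$ of $w^*TW$ with $v(\tau)\in T\Lambda_\tau$, and every tangent vector of $\Lambda_\tau$ is the value of one of them. For two variation fields along a leaf, $\Theta(v,v')$ is holomorphic and purely imaginary. Hence
\begin{equation}\label{eq:const}
\Theta(v,v')\ \text{is constant.}
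\end{equation}

\subsection{Preservation of Convexity}
\begin{lemma}\label{lem:max}
For an admissible solution and every $\tau\in\overline\MR$,
\begin{equation}\label{eq:convex}
\{\tau\}\times\Lambda_\tau\subset K,\qquad c|v|^2\le\re q(v)\le|q(v)|\le C|v|^2\quad\text{on }T\Lambda_\tau .
\end{equation}
Furthermore $|v|\le C|\pi_*v|$ on $T\Lambda_\tau$, the second derivatives of $\Phi(\tau,\cdot)$ are bounded by $C$, and $\omega_{\Phi(\tau,\cdot)}\ge C^{-1}\omega_0$. Here $C$ depends only on $U,S,Z,K_0$ and $c$.
\end{lemma}
\begin{proof}
The graph of a leaf is a holomorphic disc in $U$ with boundary in $K_0$, so it lies in $K$. For a variation field, $q(v)$ and $dZ(0,v)$ are holomorphic in $\tau$. Thus $\re q(v)-c|v|^2$ is superharmonic. It is non-negative on $\partial\MR$, hence in $\MR$. The upper bound in \eqref{eq:convex} holds since $K$ is compact.

By \eqref{eq:q}, $c|v|^2\le C|\xi||v|$. So $|v|\le C|\xi|$, which bounds $A$ and $B$. Adding \eqref{eq:req} for $\xi$ and for $i\xi$ gives the lower bound for $A$.
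\end{proof}

\subsection{Estimates for the Leaves}
\begin{lemma}\label{lem:leaves}
Let $\MR$ range over a family of domains with uniformly smooth boundaries. Then the leaves of all admissible solutions are uniformly bounded in $C^k(\overline\MR)$, for every $k$.
\end{lemma}
\begin{proof}
By (F2) it is enough to bound the derivative of $G(\tau)=Z(\tau,w(\tau))$. Suppose that $M_j=\max|G_j'|\to\infty$ for a sequence of leaves. The maximum is attained at a boundary point $\tau_j$. Let $\nu_j$ be the inner unit normal there, and consider $w_j(\tau_j+\nu_j\zeta/M_j)$.

After passing to a subsequence, $\tau_j\to\tau_\infty$ in $C_L$. By (F2) the rescaled maps converge, locally in $C^1$ up to the boundary, to a holomorphic map $\hat w$ on $\{\re\zeta\ge0\}$. We have $(\tau_\infty,\hat w)\in K$ and $|\hat w'|\le1=|\hat w'(0)|$. The boundary values of $\hat w$ lie in $\Lambda_{\psi_t}$, with $t=\re\tau_\infty$.

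On the boundary, $i\hat w'$ is tangent to $\Lambda_{\psi_t}$. So $h=\re q(i\hat w')$ is a bounded harmonic function whose boundary values are non-negative and not identically zero. Hence $h>0$, and Harnack's inequality gives $h(s)\ge h(1)/s$ for real $s\ge1$. But $Z(\tau_\infty,\hat w)$ is bounded, so Cauchy's estimate gives $h(s)=O(s^{-2})$. This is a contradiction.
\end{proof}

By a \emph{Jacobi field} along a holomorphic map $w$ with boundary values in the $\Lambda_{\psi_t}$ we mean a holomorphic section of $w^*TW$, smooth up to the boundary, which is tangent to $\Lambda_{\psi_t}$ on the boundary. Variation fields are Jacobi fields.

\section{Existence of Non-Degenerate Geodesics}\label{sec:existence}
\subsection{Regular Solutions over Discs by the Method of Continuity}
\begin{proposition}\label{prop:disc}
An admissible solution exists for every bounded convex domain $\MR\subset\{\re\tau\in I\}$ with smooth boundary.
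\end{proposition}
\begin{proof}
Fix $\tau_0\in\MR$ and put $\MR_s=\tau_0+s(\MR-\tau_0)$ for $0<s\le1$. We identify $\MR_s$ with $\MR$ by dilation. As $s\to0$, the boundary values tend in $C^\infty$ to the constant $\psi_{\re\tau_0}$, for which the constant solution is regular. By (F1), the set of $s$ for which there is an admissible solution over $\MR_s$ contains all small $s$ and is open.

To see that it is closed, we bound admissible solutions in $C^\infty$ for $s\ge s_0>0$. By Lemma \ref{lem:max}, a $C^\infty$ limit is again admissible.

Write the leaves as $w(\tau,a)$, $a\in V$, with $\pi w(\tau_0,a)=a$. By Lemma \ref{lem:leaves} they form a precompact family in $C^\infty$. Let $v$ be a Jacobi field along any map in the closure of this family, with $\pi_*v(\tau_0)=0$. The harmonic function $\re q(v)$ vanishes at $\tau_0$ and is at least $c|v|^2$ on the boundary. So $v=0$.

By the Schauder estimates and compactness, all smooth sections $Y$ of $w^*TW$ therefore satisfy
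\[
\|Y\|_{C^{k+1,\alpha}}\le C_k\Big(\|\bar\partial Y\|_{C^{k,\alpha}}+\|Y\bmod T\Lambda_{\psi_t}\|_{C^{k+1,\alpha}(\partial\MR_s)}+|\pi_*Y(\tau_0)|\Big),
\]
with $C_k$ independent of the leaf. Apply this to the covariant derivatives of $w$ of order $m$ with respect to $a$. We differentiate the equation $\bar\partial w=0$, the boundary condition and the normalization, and find that the right-hand side is controlled by the $a$-derivatives of order less than $m$. By induction, $w$ is bounded in $C^\infty(\overline{\MR_s}\times V)$.

Put $f=\pi w$. By \eqref{eq:const}, the diffeomorphism $f(\tau,\cdot)$ pulls $\omega_{\Phi(\tau,\cdot)}$ back to $\omega_{\Phi(\tau_0,\cdot)}$. Its Jacobian is bounded below by Lemma \ref{lem:max}, so the inverse maps are also bounded in $C^\infty$. Finally, for fixed $a$ the function $u(\tau)=\Phi(\tau,f(\tau,a))$ solves $i\ddbar u=-f^*\omega_0$, with boundary value $\psi_{\re\tau}(f(\tau,a))$. Hence $\Phi$ is bounded in $C^\infty$.
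\end{proof}

\subsection{From Long Discs to the Strip}
\begin{proposition}\label{prop:sufficient}
Let $I=[0,1]$. The weak geodesic $\Phi$ joining $\psi_0$ and $\psi_1$ is of class $C^2$ on $\MS\times V$ and satisfies the conclusions of Lemma \ref{lem:max}.
\end{proposition}
\begin{proof}
Let $\MR_T\subset\MS$ be the smooth convex domain obtained by attaching translates of two fixed caps to $\{0<t<1,\ |y|\le T\}$. Let $\Phi^T$ be the admissible solution over $\MR_T$. By the comparison principle, $|\Phi^T-\Phi|$ is at most a fixed multiple of the harmonic measure of the caps. So $\Phi^T\to\Phi$ locally uniformly on $\MS\times V$. By Lemma \ref{lem:max}, the first derivatives along $V$ converge as well. It remains to prove the convergence of second derivatives.

\emph{Step 1: a local estimate.} Let $v$ be a variation field of $\Phi^T$ and let $|y_0|\le T-3$. The function $\re q(v)$ is non-negative, harmonic and comparable to $|v|^2$. The mean value property, applied after a conformal map, bounds its integral over $\MS\cap\{|y-y_0|\le2\}$ by $C|v(\frac12+iy_0)|^2$. By Lemma \ref{lem:leaves} and (F2),
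\begin{equation}\label{eq:local}
\|v\|_{C^2(\MS\cap\{|y-y_0|\le1\})}\le C\,|v(\tfrac12+iy_0)| .
\end{equation}
The form $\Theta$ is uniformly non-degenerate on $T\Lambda_\tau$. Pairing $v$ with the other variation fields and using \eqref{eq:const} and \eqref{eq:local}, we also get $|v(\tau)|\ge C^{-1}|v(\frac12+iy_0)|$ for $|y-y_0|\le1$.

\emph{Step 2: convergence of the leaves.} Let $\partial_\tau+X^T$ span the kernel of $\Omega_0+i\ddbar\Phi^T$, so that $f'=X^T(\tau,f)$ along leaves. For a variation field, $\xi'=(d_zX^T)\xi$, and $|\xi'|\le C|\xi|$ by Step 1. The derivative of $X^T$ along a leaf is $f''$, which is bounded. So the $X^T$ are uniformly Lipschitz on $\{|y|\le T-3\}$.

From now on $T$ runs through a sequence for which $X^T$ converges locally uniformly to a Lipschitz field $X$. Let $x_j\to x$ in $\MS\times V$ and $T_j\to\infty$. The leaves of $\Phi^{T_j}$ over $x_j$ converge, smoothly on compact sets, to the lift $w$ of the unique integral graph of $\partial_\tau+X$ through $x$. The map $w$ depends only on $x$.

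\emph{Step 3: convergence of the tangent spaces.} By Step 1, along a subsequence the spaces of variation fields of these leaves converge to a real $2n$-dimensional space $E$ of Jacobi fields along $w$. On $E$ the pairing $\Theta$ is constant, purely imaginary and non-degenerate. The elements of $E$ satisfy the inequalities in \eqref{eq:convex} and \eqref{eq:local}. We claim that $E$ depends only on $x$.

By \eqref{eq:convex} there is $\theta<1$ such that $|\arg q(v)|<\theta\pi/2$ for $0\ne v\in E$. The function $q(v)^{1/\theta}$ maps the strip to the right half-plane. The Schwarz--Pick lemma on the line $t=\frac12$, together with \eqref{eq:local}, gives
\begin{equation}\label{eq:growth}
|v(\tau)|^2\le C_v\,e^{\theta\pi|y|}\qquad\text{on }\MS .
\end{equation}

Let $E'$ be the space obtained from another choice of sequences, and take $v\in E$ and $v'\in E'$. The harmonic function $\re\Theta(v,v')$ vanishes on $\partial\MS$ and is $O(e^{\theta\pi|y|})$. Since $\theta<1$, it is zero by the Phragm\'en--Lindel\"of principle. So $\Theta(v,v')$ is an imaginary constant. A real basis of $E$ is a complex frame of $w^*TW$ with constant imaginary pairings. Hence the coefficients of $v'$ in this frame are real constants, and $E'=E$.

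By \eqref{eq:tangent}, the matrices $A^{T_j}(x_j)$ and $B^{T_j}(x_j)$ therefore have limits that depend only on $x$. This means that $A^T$ and $B^T$ converge locally uniformly on $\MS\times V$. So do
\[
\Phi^T_{\tau\bar\beta}=-(X^T)^\alpha A^T_{\alpha\bar\beta}\qquad\text{and}\qquad\Phi^T_{\tau\bar\tau}=A^T_{\alpha\bar\beta}(X^T)^\alpha\overline{(X^T)^\beta}.
\]
As $\Phi$ does not depend on $y$, the limits account for all of its second derivatives. Thus $\Phi\in C^2(\MS\times V)$, and the estimates of Lemma \ref{lem:max} pass to the limit.
\end{proof}

This proves the sufficiency in Theorem \ref{thm:main}, and also its last assertion.

\section{Necessity of Convexity}\label{sec:necessity}
Let $\Phi=\varphi_t$ be a non-degenerate geodesic with $\varphi_0,\varphi_1\in\MH$. Put $\Lambda_t=\Lambda_{\varphi_t}$ and
\[
\ML=\{(\tau,w)\in\MS\times W\mid w\in\Lambda_t\}.
\]
This is a $C^1$ manifold with boundary, invariant under translation in $y$. A \emph{leaf} is a holomorphic map $w(\tau)$ whose graph lies in $\ML$.

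\subsection{The Foliation}
Foliations for general $C^2$ solutions are studied in \cite{YY}. We derive what we need from section \ref{sec:existence}.

\begin{lemma}\label{lem:foliation}
$\ML$ is the disjoint union of the graphs of leaves $w(\cdot,a):\MS\to W$, $a\in V$, whose derivatives in $\tau$ are uniformly bounded. The foliation is invariant under translation in $y$. For each $\tau\in\MS$, the map $w(\tau,\cdot):V\to\Lambda_t$ is a $C^1$ diffeomorphism. The variation fields $\partial_aw$ are continuous on $\MS\times V$ and holomorphic in $\tau$, and they satisfy \eqref{eq:const}.
\end{lemma}
\begin{proof}
Fix $t_0\in[0,1]$. The planes $\{\eta=B\xi\}$ form a continuous field on $\Lambda_{t_0}$. By (F3) we can approximate it by a splitting $S^0$, independent of $\tau$, on a Stein neighborhood of $\Lambda_{t_0}$. By \eqref{eq:req}, $\varphi_t$ is strictly $S^0$-convex for $t$ near $t_0$.

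\emph{The interior.} Let $0<t_0<1$. Approximate $\varphi_t$ near $t_0$, in $C^2$, by smooth paths. They satisfy \eqref{eq:data} with fixed $K_0$ and $c$. Over a small disc $\MR$ centered at $t_0$, Proposition \ref{prop:disc} gives admissible solutions $\Phi^j$. By comparison and Lemma \ref{lem:max}, they converge to $\Phi$ together with their first derivatives along $V$.

By \eqref{eq:convex} and Harnack's inequality, the maps between slices defined by their leaves are uniformly bi-Lipschitz over compact subsets of $\MR$. In the limit, $\ML$ is covered over $\MR$ by leaves $w(\tau,a)$, with $w(\tau,\cdot)$ bi-Lipschitz.

Let $\partial_\tau+X$ span the kernel of $\Omega_0+i\ddbar\Phi$. For any leaf $w=(f,p)$, the equation $\bar\partial p=0$ says that $f'=X(\tau,f)$. Cauchy's estimate for the leaves just found shows that $X$ is locally Lipschitz in $z$. So leaves are unique, and they fit together to a translation invariant foliation over the open strip.

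Difference quotients of $w$ in $a$ are locally bounded. Every limit of them is a holomorphic field $v$ with $v(\tau)\in T\Lambda_t$. Such fields have constant pairings, and they attain every initial value at a given $\tau$. Since $\Theta$ is non-degenerate on $T\Lambda_t$, they are determined by their initial values. Therefore $\partial_aw$ exists, and by normality it is continuous.

\emph{The boundary.} Since $\Phi\in C^2(\MS\times V)$, the derivatives $w'$ are bounded. So the leaves extend to $\partial\MS$, with values in the smooth totally real manifolds $\Lambda_0$ and $\Lambda_1$. By (F2) they are uniformly smooth up to the boundary.

Take $S^0$ for $t_0=0$. Near $\{t=0\}$, $|v|^2$ is comparable to the harmonic function $\re q_{S^0}(v)$. So a variation field $v$ is locally in $H^2$, with a bound in terms of its value at an interior point. Its boundary values lie in $T\Lambda_0$ almost everywhere. By (F2), $v$ is smooth up to $\{t=0\}$, with uniform bounds. The same holds at $t=1$.

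Hence $\partial_aw$ is continuous on $\MS\times V$, and \eqref{eq:const} holds up to the boundary. It follows that $w(\tau,\cdot)$ is a local diffeomorphism for $\tau\in\partial\MS$. Being homotopic to a diffeomorphism, it is a diffeomorphism.
\end{proof}

\subsection{A Splitting along the Leaves}
\begin{lemma}\label{lem:mirror}
There is a continuous field $S^*$ on $\ML$ of Lagrangian planes transverse to the fibers of $\pi$, which is holomorphic along the leaves and invariant under translation in $y$, such that $q^*=q_{S^*}$ has positive definite real part on $T\Lambda_t$.
\end{lemma}
\begin{proof}
Fix a leaf, and let $E$ be its real space of variation fields. Evaluation identifies $E\otimes\C$ with $T_{w(\tau)}W$, holomorphically in $\tau$. It takes $E$ to $T\Lambda_t$, and it makes $\Theta$ constant. Let $F(\tau)\subset E\otimes\C$ correspond to the tangent space of the fiber of $\pi$. This is a holomorphic family of Lagrangian subspaces.

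By \eqref{eq:tangent}, the conjugate of $x=(0,A\bar\xi)$ with respect to $E$ is $\bar x=(\xi,B\xi)$. So $\Theta(x,\bar x)=A_{\alpha\bar\beta}\xi^\alpha\bar\xi^\beta$ is positive on every $F(\tau)$. Define the plane $S^*$ at $(\tau,w(\tau))$ to be
\[
\overline{F(1-\bar\tau)} .
\]
It is holomorphic in $\tau$, and it is continuous on $\ML$ by Lemma \ref{lem:foliation}. It is translation invariant because $\tau\mapsto1-\bar\tau$ commutes with translation in $y$. Transversality and positivity follow from Lemma \ref{lem:algebra}.
\end{proof}

By translation invariance and compactness, the positivity of $\re q^*$ is uniform.

\subsection{Stein Neighborhoods}
Fix a Hermitian metric on $W$. From now on lengths and distances refer to it. Put $d=d(\tau,w)=\dist(w,\Lambda_t)$. Since $\ML$ is only known to be $C^1$, we do not differentiate $d^2$. Instead we use a supremum of quadratic functions, in the manner of Fitzpatrick's function for monotone operators \cite{Fitzpatrick}.

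\begin{lemma}\label{lem:tube}
On a neighborhood $\{d<r'\}$ of $\ML$ in $\MS\times W$ there is a continuous function $\Psi$, independent of $y$, with $C^{-1}d^2\le\Psi\le Cd^2$. For $0<t<1$, $\Psi$ is plurisubharmonic and $\Psi+Ct^2$ is strictly plurisubharmonic.
\end{lemma}
\begin{proof}
Cover $\bigcup_t\Lambda_t$ by finitely many charts $W_j$. Choose smooth functions $\chi_j:W\to[0,1]$, compactly supported in $W_j$, with $\max_j\chi_j=1$ on $\bigcup_t\Lambda_t$. For $x\in\Lambda_t\cap\operatorname{supp}\chi_j$ and $\dist(x,w)\le r$, let $u\in T_xW$ be the difference $w-x$ in the $j$-th chart. Put
\[
h_j(\tau,x,w)=-\re q^*_{\tau,x}(u)+\epsilon\,e^{Mt^2+\chi_j(x)}|u|^2,\qquad\Psi(\tau,w)=\max_{j,x}h_j(\tau,x,w).
\]
We choose $M$ large, and then $\epsilon$, $r$, $r'$ small, in this order.

Let $x=x(\tau)$ run along a leaf. Then $u$ is a holomorphic section of $x^*TW$ in the variables $(\tau,w)$, and the first term of $h_j$ is pluriharmonic. Since $|x'|$ is uniformly bounded, the metric $e^{Mt^2+\chi_j}|\cdot|^2$ on $x^*TW$ has negative curvature if $M$ is large. So $h_j(\tau,x(\tau),w)$ is plurisubharmonic. Its Levi form is also bounded below by $c|dw|^2-C|d\tau|^2$, with uniform constants.

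Let $x_0\in\Lambda_t$ be a point nearest to $w$. The $\Lambda_t$ are uniformly $C^1$, and $\re q^*$ is uniformly positive on their tangent spaces. Hence, for small $\epsilon$ and $r$,
\[
h_j(\tau,x,w)\le-c\,\dist(x,w)^2+Cd^2 .
\]
For a lower bound, write $w-x_0=e_1+ie_2$ with $e_1,e_2\in T_{x_0}\Lambda_t$. Then $|e_1|\le Cd$ and $|e_2|\ge cd$. Take $x\in\Lambda_t$ with $x-x_0=e_1+o(d)$. Then $u=ie_2+o(d)$, and $h_j\ge cd^2$. Therefore $\Psi$ is comparable to $d^2$, and every maximizing pair $(j,x)$ has $\dist(x,w)\le Cd$.

There is always a maximizing pair with $\chi_j(x)>0$. This is clear if $u=0$. If $u\ne0$ and $\chi_j(x)=0$, pass to an index $l$ with $\chi_l(x)=1$. This changes $u$ by $O(|u|^2)$, so it increases the value by at least $c\epsilon|u|^2-C|u|^3>0$.

Following the leaf through such a maximizing point, we obtain a function $h_j(\tau,x(\tau),w)$ which lies below $\Psi$ near the given point and equals $\Psi$ there. Also $\Psi$ is upper semicontinuous, by compactness of the set of competitors. Continuity and both plurisubharmonicity statements follow.
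\end{proof}

For small $\delta$, let $\tilde U_\delta=\{0<t<1,\ \Psi<\delta\}$. For every $L$, the function
\[
\Psi+Ct^2-\log(\delta-\Psi)-\log\big(t(1-t)\big)
\]
is a strictly plurisubharmonic exhaustion of $\tilde U_\delta/iL\Z$. So this quotient is Stein. We write $U_\delta=\tilde U_\delta/i\Z$. Put
\[
\ell_s(\tau,w)=(s+(1-2s)\tau,\ w).
\]
For fixed $\delta_0$ and small $s_0>0$, the set $U'=\ell_{s_0}^{-1}(\tilde U_{\delta_0})/i\Z$ is a Stein neighborhood of the compact set $\ML/i\Z$, boundary included. It contains $U_\delta$ as a relatively compact subset when $\delta$ is small.

\subsection{Holomorphic Approximation}
The next lemma adapts the Gaussian approximation method of \cite{Berndtsson,BT}.

\begin{lemma}\label{lem:approx}
Let $\delta$ be small. Let $G$ be a continuous function on $\ML/i\Z$ which is holomorphic along the leaves. Then there are holomorphic functions $G_k$ on $U_\delta$ such that $G_k(\tau,w)-G(\tau,x)\to0$ as $k\to\infty$, uniformly for
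\begin{equation}\label{eq:range}
k^{-2}\le t\le1-k^{-2},\qquad x\in\Lambda_t,\qquad\dist(w,x)\le k^{-1}.
\end{equation}
\end{lemma}
\begin{proof}
Let $Z:U'\to\C^N$ be a holomorphic embedding. Let $\Pi:U'\times\C^N\to TW$ be a holomorphic left inverse of the bundle map $v\mapsto dZ(0,v)$. For $x\in\Lambda_t$ put
\[
Q(\tau,x,w)=q^*_{\tau,x}\Big(\Pi_{\tau,x}\big(Z(\tau,w)-Z(\tau,x)\big)\Big).
\]
As in the previous proof, for a small $r>0$ and $\dist(x,w)\le r$,
\begin{equation}\label{eq:Q}
\re Q\ge c\,\dist(x,w)^2-Cd^2 .
\end{equation}
Let $\chi(x,w)$ be a smooth function, equal to $1$ for $\dist(x,w)\le r/2$ and to $0$ for $\dist(x,w)\ge r$. Let $\mu_t$ be the measure $\pi^*\omega_{\varphi_t}^n$ on $\Lambda_t$, and define
\[
I_kG(\tau,w)=k^n\int_{\Lambda_t}G(\tau,x)\,e^{-kQ(\tau,x,w)}\chi(x,w)\,d\mu_t(x).
\]

Parametrize $\Lambda_t$ by the leaves. By \eqref{eq:const}, $\mu_t$ becomes a measure on $V$ which does not depend on $\tau$. Apart from $\chi$, the integrand becomes holomorphic in $(\tau,w)$. Where $d\chi\ne0$, \eqref{eq:Q} gives $\re Q\ge cr^2/8$ if $\delta$ is small. Hence, for some $\beta>0$,
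\[
|\bar\partial I_kG|\le Ce^{-\beta k}\qquad\text{on }U_\delta .
\]

Next rescale the integration variable by $\sqrt k$. In the range \eqref{eq:range} we have $\sqrt k\dist(w,x)\to0$. So \eqref{eq:Q} and dominated convergence give $I_kG(\tau,w)-(GJ)(\tau,x)\to0$ uniformly, where
\[
J(\tau,x)=\int_{T_x\Lambda_t}e^{-q^*(v)}d\mu_t(v).
\]
Along a leaf, $J$ is a non-zero constant times $(\det q^*)^{-1/2}$, the determinant being taken in a basis of variation fields. So $J$ is continuous, nowhere zero and holomorphic along the leaves. We may thus apply the above to $G/J$.

By (F4) there are $u_k$ on $U_\delta$ with $\bar\partial u_k=\bar\partial I_k(G/J)$ and $\|u_k\|_{L^2}\le Ce^{-\beta k}$. For large $k$, each point $(\tau,w)$ in the range \eqref{eq:range} is the center of a ball of radius $ck^{-2}$ in $U_\delta$. The interior estimate for $\bar\partial$ gives $|u_k(\tau,w)|\le Ck^{4n+2}e^{-\beta k}$. Take $G_k=I_k(G/J)-u_k$.
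\end{proof}

\begin{proof}[Proof of the necessity in Theorem \ref{thm:main}]
Choose a splitting on $U'$, and realize the pull-back of $\mathrm{Sym}^2T^*V$ as a direct summand of a trivial bundle on $U'$. The difference between $S^*$ and the chosen splitting is then a vector of functions to which Lemma \ref{lem:approx} applies. Projecting the approximations back to the summand, we get splittings $S_k$ on $U_\delta$ with $S_k(\tau,w)-S^*(\tau,x)\to0$ uniformly in the range \eqref{eq:range}.

Since $\varphi_0$ and $\varphi_1$ are smooth, there are smooth paths $\psi^k_t$ with these endpoints and $\|\psi^k-\varphi\|_{C^2([0,1]\times V)}\le k^{-2}$. Let $s=k^{-2}$ and $L=(1-2s)^{-1}$, and put
\[
U=\ell_s^{-1}(\tilde U_\delta)/iL\Z,\qquad S=S_k\circ\ell_s .
\]
Then $U$ is Stein and $S$ is a splitting on it.

For $t\in[0,1]$, the number $t'=s+(1-2s)t$ lies in $[k^{-2},1-k^{-2}]$, and $|t-t'|\le k^{-2}$. So each point of $\Lambda_{\psi^k_t}$ is within $Ck^{-2}$ of the point of $\Lambda_{t'}$ in the same fiber. The tangent spaces at these two points differ by $o(1)$, uniformly. By Lemma \ref{lem:mirror}, $\psi^k_t$ is strictly $S$-convex when $k$ is large.
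\end{proof}

\section{Openness and Explicit Conditions}\label{sec:applications}
\begin{proof}[Proof of Theorem \ref{thm:open}]
Let $\varphi_0$ and $\varphi_1$ be joined by a non-degenerate geodesic. By Theorem \ref{thm:main} they are joined by a convex path $\psi_t$. If $\tilde\varphi_0,\tilde\varphi_1\in\MH$ are close to $\varphi_0,\varphi_1$ in $C^2$, then the paths
\[
\psi_t+(1-t)(\tilde\varphi_0-\varphi_0)+t(\tilde\varphi_1-\varphi_1)
\]
satisfy \eqref{eq:data} with one choice of $U,S,K_0$ and $c$. Proposition \ref{prop:sufficient} gives non-degenerate geodesics with a uniform lower bound.

Each part of $\psi_t$ is, after rescaling $\tau$, again a convex path on $[0,1]$. So $s\mapsto(\psi_0,\psi_s)$ joins $(\varphi_0,\varphi_1)$ to the diagonal within the set in question, and the diagonal is path connected.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:explicit}]
In normal coordinates we can take $\rho=|z|^2+O(|z|^4)$, so that $P=p-\bar z+O(|z|^3)$. At $z=0$ the Levi form of $|P|^2=b^{\alpha\bar\beta}P_\alpha\overline{P_\beta}$ is therefore
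\[
|\eta|^2+|\xi|^2+R(\xi,\bar\xi,\zeta,\bar\zeta),\qquad\zeta^\alpha=b^{\alpha\bar\beta}\overline{P_\beta}.
\]
Suppose that the bisectional curvature is at least $-\kappa$. Then $|P|^2$ is strictly plurisubharmonic on $\{\kappa|P|^2<1\}$. So this set, and all smaller sublevel sets of $|P|^2$, are Stein. For $\kappa=0$ this is a result of Greb and Wong \cite{GW}.

(a) The matrices $S^\nabla_{\alpha\beta}=\rho_{\alpha\beta}+\Gamma^\gamma_{\alpha\beta}P_\gamma$ define a smooth field of planes on $W$, and $B-S^\nabla=\nabla\nabla\varphi$ on $\Lambda_\varphi$. Apply (F3) to $\{P=0\}$. For small $\varepsilon$ we obtain a splitting $S$ on the Stein set $C_1\times\{|P|<\varepsilon\}$ with $|S-S^\nabla|<\delta$. The two inequalities in (a) hold along the linear path between the potentials. By \eqref{eq:req} this path is strictly $S$-convex, and Theorem \ref{thm:main} applies.

(b) Put
\[
S_{\alpha\beta}=\rho_{\alpha\beta}+\Gamma^\gamma_{\alpha\beta}P_\gamma-\tfrac12R_\alpha{}^\gamma{}_\beta{}^\delta P_\gamma P_\delta .
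\]
This is a polynomial in $p$. We have $\partial_{\bar\mu}P_\gamma=-b_{\gamma\bar\mu}$ and $\partial_{\bar\mu}\Gamma^\gamma_{\alpha\beta}=-R_\alpha{}^\gamma{}_{\beta\bar\mu}$. Since $\nabla R=0$, the tensor $R_\alpha{}^\gamma{}_\beta{}^\delta$ is holomorphic. Hence
\[
\partial_{\bar\mu}S_{\alpha\beta}=\big(\rho_{\alpha\beta\bar\mu}-\Gamma^\gamma_{\alpha\beta}b_{\gamma\bar\mu}\big)-R_\alpha{}^\gamma{}_{\beta\bar\mu}P_\gamma+R_\alpha{}^\gamma{}_{\beta\bar\mu}P_\gamma=0 .
\]
So $S$ is a splitting on the Stein set $C_1\times\{\kappa|P|^2<1\}$. By \eqref{eq:req}, the two inequalities in (b) express strict $S$-convexity. They are open conditions, so a path satisfying them can be smoothed. Theorem \ref{thm:main} gives the conclusion.
\end{proof}

\appendix
\section{An Algebra Lemma}
\begin{lemma}\label{lem:algebra}
Let $E$ be a real vector space of dimension $2n$. Let $\Theta$ be a complex symplectic form on $E\otimes\C$ which is purely imaginary on $E$. Let $F$ and $F'$ be Lagrangian subspaces on which $H(x)=\Theta(x,\bar x)$ is positive definite. Then $\overline{F'}$ is Lagrangian and $E\otimes\C=F\oplus\overline{F'}$. If $0\ne v\in E$ and $v=x+g$ in this decomposition, then $\re\Theta(x,g)>0$.
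\end{lemma}
\begin{proof}
We have $\overline{\Theta(x,x')}=-\Theta(\bar x,\bar x')$ and $H(\bar x)=-H(x)$. So $\overline{F'}$ is Lagrangian and $H$ is negative definite on it, which gives the direct sum.

Since $F$ and $\overline{F'}$ are Lagrangian, $\Theta(x,g)=\Theta(x,v)=\Theta(v,g)$. Substituting $v=\bar x+\bar g$, we get
\[
2\Theta(x,g)=H(x)-H(g)+\Theta(x,\bar g)+\Theta(\bar x,g).
\]
The sum of the last two terms is purely imaginary. Thus $2\re\Theta(x,g)=H(x)-H(g)>0$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BT} M. S. Baouendi, F. Treves, A property of the functions and distributions annihilated by a locally integrable system of complex vector fields, Ann. of Math. 113 (1981).
\bibitem{Berndtsson} B. Berndtsson, Integral kernels and approximation on totally real submanifolds of class $C^1$, Math. Ann. 243 (1979).
\bibitem{Chen} X. Chen, The space of K\"ahler metrics, J. Differential Geom. 56 (2000).
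\bibitem{CFH} X. Chen, M. Feldman, J. Hu, Geodesic convexity of small neighborhood in the space of K\"ahler potentials, J. Funct. Anal. 279 (2020).
\bibitem{CTW} J. Chu, V. Tosatti, B. Weinkove, On the $C^{1,1}$ regularity of geodesics in the space of K\"ahler metrics, Ann. PDE 3 (2017).
\bibitem{DarvasMorse} T. Darvas, Morse theory and geodesics in the space of K\"ahler metrics, Proc. Amer. Math. Soc. 142 (2014).
\bibitem{DarvasSurvey} T. Darvas, A decade of metric geometry in the space of K\"ahler metrics, arXiv:2604.18981.
\bibitem{DL} T. Darvas, L. Lempert, Weak geodesics in the space of K\"ahler metrics, Math. Res. Lett. 19 (2012).
\bibitem{DonSym} S. K. Donaldson, Symmetric spaces, K\"ahler geometry and Hamiltonian dynamics, Amer. Math. Soc. Transl. Ser. 2, 196 (1999).
\bibitem{DonDiscs} S. K. Donaldson, Holomorphic discs and the complex Monge--Amp\`ere equation, J. Symplectic Geom. 1 (2002).
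\bibitem{Fitzpatrick} S. Fitzpatrick, Representing monotone operators by convex functions, Proc. Centre Math. Anal. Austral. Nat. Univ. 20 (1988).
\bibitem{GW} D. Greb, M. L. Wong, Canonical complex extensions of K\"ahler manifolds, J. London Math. Soc. 101 (2020).
\bibitem{Guan} D. Guan, On modified Mabuchi functional and Mabuchi moduli space of K\"ahler metrics on toric bundles, Math. Res. Lett. 6 (1999).
\bibitem{GP} P. Guan, D. H. Phong, A maximum rank problem for degenerate elliptic fully nonlinear equations, Math. Ann. 354 (2012).
\bibitem{GS} W. Guo, Z. Sheng, Branched covers and fiberwise degeneration along weak K\"ahler geodesics, arXiv:2611.07451.
\bibitem{HW} F. R. Harvey, R. O. Wells, Holomorphic approximation and hyperfunction theory on a $C^1$ totally real submanifold of a complex manifold, Math. Ann. 197 (1972).
\bibitem{Hormander} L. H\"ormander, An Introduction to Complex Analysis in Several Variables, 3rd ed., North-Holland, 1990.
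\bibitem{HuObstacle} J. Hu, An obstacle for higher regularity of geodesics in the space of K\"ahler potentials, arXiv:1808.03498.
\bibitem{HuLower} J. Hu, A metric lower bound estimate for geodesics in the space of K\"ahler potentials, J. Geom. Anal. 34 (2024).
\bibitem{HuConvex} J. Hu, The preservation of convexity by geodesics in the space of K\"ahler potentials on complex affine manifolds, arXiv:2211.12678.
\bibitem{HuRing} J. Hu, A maximum rank theorem for solutions to the homogenous complex Monge--Amp\`ere equation in a $\C$-convex ring, arXiv:2307.11657.
\bibitem{Lempert} L. Lempert, La m\'etrique de Kobayashi et la repr\'esentation des domaines sur la boule, Bull. Soc. Math. France 109 (1981).
\bibitem{LV} L. Lempert, L. Vivas, Geodesics in the space of K\"ahler metrics, Duke Math. J. 162 (2013).
\bibitem{Mabuchi} T. Mabuchi, Some symplectic geometry on compact K\"ahler manifolds I, Osaka J. Math. 24 (1987).
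\bibitem{MS} D. McDuff, D. Salamon, $J$-holomorphic Curves and Symplectic Topology, 2nd ed., Amer. Math. Soc., 2012.
\bibitem{Narasimhan} R. Narasimhan, The Levi problem for complex spaces II, Math. Ann. 146 (1962).
\bibitem{Semmes} S. Semmes, Complex Monge--Amp\`ere and symplectic manifolds, Amer. J. Math. 114 (1992).
\bibitem{Slodkowski} Z. Slodkowski, Polynomial hulls with convex fibers and complex geodesics, J. Funct. Anal. 94 (1990).
\bibitem{Vekua} N. P. Vekua, Systems of Singular Integral Equations, Noordhoff, 1967.
\bibitem{XY} X. Xiao, Q. Yao, Spatial degeneracy along weak geodesics in the space of K\"ahler potentials, arXiv:2611.00744.
\bibitem{YY} Y. Yang, Z. You, Foliations and laminar currents for $C^2$ maximal plurisubharmonic functions, arXiv:2610.28262.
\end{thebibliography}
\end{document}
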